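\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heps}{\hat\varepsilon}
\newcommand{\hE}{\hat E}
\newcommand{\ec}{\mathfrak{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Non-scattering wave numbers of ellipses and ellipsoids]{Non-scattering wave numbers of ellipses and ellipsoids for the Helmholtz and Maxwell equations}
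\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homogeneous penetrable inclusion without radial symmetry can have infinitely many non-scattering wave numbers, that is, wave numbers at which its far-field operator is not injective. For an ellipse of eccentricity $\ec$ and index $n \neq 1$ the answer is complete: every real transmission eigenvalue is a non-scattering wave number if $n \ec^2 \le 1$, and there is no non-scattering wave number if $n \ec^2 > 1$. In higher dimensions, the second statement remains true and the first holds for small eccentricity. We also obtain infinitely many non-scattering wave numbers for the Maxwell equations in nearly spherical, weakly anisotropic dielectric ellipsoids. The proofs concern two equations with the same Cauchy data. A variational estimate, applied to the tails of polynomial expansions, shows that on any ellipsoid the solutions are entire. A Fourier--Laplace analysis on the complexified boundary then gives the threshold.
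\end{abstract}

\maketitle

\noindent{\bf Key words}: non-scattering wave numbers, transmission eigenvalues, far-field operator, Herglotz waves, Cauchy problems, ellipsoids, Maxwell equations.

\medskip
\noindent{\bf AMS subject classifications}: 35P25, 35J05, 35R30, 35Q61, 78A46.

\tableofcontents

\section{Introduction}

A penetrable inclusion may leave a particular incident wave undisturbed. When this happens, the far-field operator loses injectivity, a property used by the sampling methods of inverse scattering \cite{CK}. In this paper, we investigate this phenomenon for homogeneous ellipses and ellipsoids.

Let $d \ge 2$, let $D \subset \mR^d$ be a bounded Lipschitz domain with connected complement, and let $n > 0$ be a constant with $n \neq 1$. Denote the unit sphere by $\mS$. For $k > 0$ and $g \in L^2(\mS)$, the \emph{Herglotz wave} with density $g$ is
\[
v_g(x) = \int_{\mS} e^{i k x \cdot \theta} g(\theta) \, d \theta.
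\]
The corresponding total field $w$ solves $\Delta w + k^2 (1 + (n-1) 1_D) w = 0$ in $\mR^d$, with $w - v_g$ outgoing. The far-field operator $F_k$ maps $g$ to the far-field pattern of $w - v_g$. We call $k$ a \emph{non-scattering wave number} if $F_k$ is not injective. By Rellich's lemma, $F_k g = 0$ if and only if $v = v_g$ is the first component of a solution $(v, w) \in [L^2(D)]^2$ of
\begin{equation}\label{ITP}
\left\{ \begin{array}{c}
\Delta v + k^2 v = 0 \quad \mbox{and} \quad \Delta w + k^2 n w = 0 \quad \mbox{in } D, \\[4pt]
w - v \in H^2_0(D).
\end{array} \right.
\end{equation}
If \eqref{ITP} has a non-zero solution, then $k$ is a (real) \emph{transmission eigenvalue}. Cakoni, Gintides, and Haddar \cite{CGH} proved that these form an infinite discrete set. The question is therefore whether $v$ can be a Herglotz wave.

For a ball this is always the case, by separation of variables; see Colton and Monk \cite{CM}. Most results for other shapes point in the opposite direction. Bl{\aa}sten, P\"aiv\"arinta, and Sylvester \cite{BPS} showed that a right corner scatters every incident wave, and Elschner and Hu \cite{EH} treated more general corners and edges. Cakoni and Vogelius \cite{CV} and Salo and Shahgholian \cite{SS} showed that a non-scattering Lipschitz boundary is analytic wherever the incident wave does not vanish. Non-scattering domains of many shapes are constructed in \cite{SS, KLSS}, with an index that is not constant. For ellipses, Vogelius and Xiao \cite{VX} and Xiao \cite{Xiao} obtained finiteness results for the set of $k$ such that $F_k g = 0$, where $g$ is \emph{fixed}. We refer to \cite{CCH, CV-survey} for surveys.

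To our knowledge, two basic questions have remained open for constant index.
\begin{enumerate}
\item[a)] Can an inclusion without radial symmetry have infinitely many non-scattering wave numbers?
\item[b)] Can an inclusion with analytic boundary have none?
\end{enumerate}
We answer both in the affirmative, in every dimension. For ellipses we obtain a full classification: all transmission eigenvalues are non-scattering wave numbers when the eccentricity is at most $1/\sqrt n$, and none is otherwise (Corollary~\ref{cor-main}). We also answer a) for the Maxwell equations (Theorem~\ref{thm2}).

Our starting point is the work of Nguyen and Sil \cite{NS} on sign-changing coefficients. Following \cite{Ng-WP}, they reduce their problem to a pair of Maxwell systems with the same Cauchy data. For ordered permittivities $\eps$ and $\heps$, they use Poincar\'e's lemma and the Helmholtz decomposition to bound
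\begin{equation}\label{NS-quantity}
\int |\langle (\eps - \heps) E, E \rangle| + |E - \hE|^2
\end{equation}
by terms of lower order. Estimates for such Cauchy problems are known to yield the discreteness of transmission eigenvalues \cite{NN, CN}. We observe that, on an ellipsoid, the variational estimate can be applied \emph{separately to each tail} of the expansion of the fields in orthogonal polynomials. The terms of lower order then become smaller as the degree grows, and the expansion converges factorially fast. Hence the fields are entire, and their Cauchy data agree on the complexified boundary. The threshold comes from a Fourier--Laplace analysis of this complex Cauchy problem.

\section{Statement of the main results}

From now on,
\[
D = \Big\{ x \in \mR^d; \; \sum_{j=1}^d x_j^2/a_j^2 < 1 \Big\} \quad \mbox{with } a_1 \ge \dots \ge a_d > 0, \qquad \ec = \sqrt{1 - a_d^2/a_1^2}.
\]
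An entire function $f$ on $\mC^d$ is of \emph{exponential type} if $|f(z)| \le C e^{C|z|}$ for some $C$. The variational approach gives the following result.

\begin{theorem}\label{thm1}
Let $d \ge 2$, $k > 0$, and let $(v, w)$ be a solution of \eqref{ITP}.
\begin{enumerate}
\item[1)] The functions $v$ and $w$ extend to entire functions of exponential type.
\item[2)] There is $c_d > 0$, depending only on $d$, such that $v$ is a Herglotz wave with real-analytic density whenever $\max\{1, n\} \, \ec^2 \le c_d$.
\end{enumerate}
\end{theorem}

By assertion 1), at each transmission eigenvalue of each ellipsoid, some entire solution of the Helmholtz equation is not scattered. The condition in assertion 2) does not involve $k$, so it covers all transmission eigenvalues at once.

\begin{remark}
It is classical that Dirichlet problems on ellipsoids preserve polynomials. Khavinson and Shapiro \cite{KS} proved that the harmonic Dirichlet problem also preserves entire functions; see Render \cite{Render} for polyharmonic equations. Assertion 1) is in this spirit.
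\end{remark}

We next consider the Maxwell equations. Let $d = 3$ and let $N$ be a constant, real, symmetric, positive definite matrix. For a dielectric of permittivity $N$, the analogue of \eqref{ITP} is to find $E, \hE \in [L^2(D)]^3$ such that
\begin{equation}\label{ITP-M}
\left\{ \begin{array}{c}
\curl \curl \hE = k^2 \hE \quad \mbox{and} \quad \curl \curl E = k^2 N E \quad \mbox{in } D, \\[4pt]
E - \hE \in H_0(\curl, D) \quad \mbox{and} \quad \curl (E - \hE) \in H_0(\curl, D).
\end{array} \right.
\end{equation}
An electromagnetic Herglotz wave is a field $v_g$ with $g \in [L^2(\mS)]^3$ and $\theta \cdot g(\theta) = 0$. It is not scattered if and only if it is the field $\hE$ of a solution of \eqref{ITP-M}.

\begin{theorem}\label{thm2}
Assume that $N - I$ is positive definite or negative definite. Let $k > 0$ and let $(E, \hE)$ be a solution of \eqref{ITP-M}.
\begin{enumerate}
\item[1)] The fields $E$ and $\hE$ extend to entire functions of exponential type.
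\item[2)] For each $n > 0$ with $n \neq 1$, there is $\delta_n > 0$, depending only on $n$, such that $\hE$ is an electromagnetic Herglotz wave with real-analytic density whenever $\ec^2 + |N - n I| \le \delta_n$.
\end{enumerate}
\end{theorem}

When $N - I$ is definite, \eqref{ITP-M} has non-zero solutions for infinitely many $k > 0$ \cite{CGH}. The dielectrics in assertion 2) thus have infinitely many non-scattering wave numbers.

\medskip
The Fourier approach shows that a restriction on the eccentricity is necessary, and gives the optimal one in the plane.

\begin{theorem}\label{thm3}
Let $k > 0$ and let $(v, w)$ be a non-zero solution of \eqref{ITP}.
\begin{enumerate}
\item[1)] If $d = 2$ and $n \ec^2 \le 1$, then $v$ is a Herglotz wave. Its density is real-analytic if $n \ec^2 < 1$.
\item[2)] If $d \ge 2$ and $n \ec^2 > 1$, then $v$ is not a Herglotz wave.
\end{enumerate}
\end{theorem}

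Combining Theorems~\ref{thm1} and \ref{thm3} with \cite{CGH}, we obtain

\begin{corollary}\label{cor-main}
Assume that $d = 2$ and $n \ec^2 \le 1$, or that $d \ge 3$ and $\max\{1, n\} \, \ec^2 \le c_d$. Then the non-scattering wave numbers of $D$ are exactly its real transmission eigenvalues, and there are infinitely many of them. If $d \ge 2$ and $n \ec^2 > 1$, then $F_k$ is injective for every $k > 0$.
\end{corollary}

\begin{remark}
For $n < 1$, the first case includes every ellipse. For $n > 1$, the critical value $\ec = 1/\sqrt n$ is the eccentricity of Descartes' elliptic lens, which refracts the rays parallel to its major axis through a focus. There is no conflict with \cite{VX, Xiao}, because our densities depend on $k$. For $d \ge 3$, we do not decide the range $c_d/\max\{1, n\} < \ec^2 \le 1/n$.
\end{remark}

Theorems~\ref{thm1} and \ref{thm2} are proved in Section~\ref{sect-var}, and Theorem~\ref{thm3} in Section~\ref{sect-Fourier}. After a dilation, we assume throughout that $a_1 = 1$. We write $A = \operatorname{diag}(a_1, \dots, a_d)$, so that $D = A B$, where $B$ is the unit ball.

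\section{Variational approach on ellipsoids}\label{sect-var}

In the first subsection, we prove an estimate for polynomial tails and a criterion for being a Herglotz wave. These are applied to the Helmholtz and Maxwell equations in the two subsections that follow.

\subsection{Some useful lemmas}

Let $\| \cdot \|$ and $(\cdot, \cdot)$ be the norm and the scalar product of $L^2(B)$. Let $\cP_m$ be the space of polynomials of degree at most $m$, and set $Q(y) = 1 - |y|^2$. For $m \ge 2$, $s \in \{0, 1, 2\}$, and $f \in L^2(B)$, define $T^s_m f$ by
\[
f - T^s_m f \in Q^s \cP_{m-s} \quad \mbox{and} \quad T^s_m f \perp \cP_{m-s}.
\]
This determines $T^s_m f$ uniquely, since $(Q^s \, \cdot, \cdot)$ is a scalar product on $\cP_{m-s}$. In particular, $\pi_m := T^0_m$ is the orthogonal projection onto $\cP_m^\perp$. These operators act on vector fields componentwise.

\begin{lemma}\label{lem-T}
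Let $m \ge 2$. For $s = 1, 2$ and $f \in H^s_0(B)$, we have $T_m^s f \in H^s_0(B)$ and
\begin{equation}\label{commute}
\partial_j T^s_m f = T^{s-1}_m \partial_j f.
\end{equation}
Moreover,
\begin{equation}\label{Jackson}
m (m-1) \| T^2_m f \| \le \| \Delta T^2_m f \| \quad \mbox{for } f \in H^2_0(B).
\end{equation}
\end{lemma}

\begin{proof}
We have $Q^s \cP_{m-s} \subset H^s_0(B)$ and $\partial_j (Q^s \cP_{m-s}) \subset Q^{s-1} \cP_{m-s+1}$. An integration by parts shows that $\partial_j T^s_m f \perp \cP_{m-s+1}$. This proves \eqref{commute}.

The operator $-\dive ((I - y \otimes y) \nabla)$ is symmetric on polynomials and equals $j(j+d)$ on $\cP_j$ modulo $\cP_{j-1}$. It therefore equals $j(j+d)$ on $\cP_j \cap \cP_{j-1}^\perp$; see also \cite{DX}. Its quadratic form is non-negative and at most $\| \nabla \cdot \|^2$. By Bessel's inequality for this form,
\[
(j+1) \| h \| \le \| \nabla h \| \quad \mbox{for } h \in H^1(B) \cap \cP_j^\perp.
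\]
Apply this to $T^2_m f \in \cP_{m-2}^\perp$ and to $\nabla T^2_m f \in \cP_{m-1}^\perp$. Since $\| \nabla^2 h \| = \| \Delta h \|$ on $H^2_0(B)$, we obtain \eqref{Jackson}.
\end{proof}

We use two Hilbert spaces, both denoted by $\cX$.

In the \emph{scalar case}, $\cX = H^2_0(B)$. For $\bu = \psi \in \cX$, we set $\| \bu \|_{\cX} = \| \Delta \psi \|$ and $T_m \bu = T^2_m \psi$.

In the \emph{Maxwell case}, $d = 3$ and $\cX = Y \times H^1_0(B)$, where $Y$ is the orthogonal complement of the curl-free fields in $[H^2_0(B)]^3$ for the scalar product $(\Delta \cdot, \Delta \cdot)$. For $\bu = (\psi, \phi) \in \cX$, we set
\[
\| \bu \|_{\cX}^2 = \| \Delta \psi \|^2 + \| \nabla \phi \|^2 \quad \mbox{and} \quad T_m \bu = (T^2_m \psi, T^1_m \phi).
\]
By \eqref{commute}, $\Delta T^2_m = \pi_m \Delta$ and $\nabla T^1_m = \pi_m \nabla$. Thus $T^2_m$ is an orthogonal projection in $H^2_0(B)$. It preserves curl-free fields, and hence $Y$. In both cases, $T_m$ is therefore an orthogonal projection of $\cX$ with finite-dimensional kernel.

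The Cauchy problems \eqref{ITP} and \eqref{ITP-M} will be written in the form
\begin{equation}\label{VF}
\big( \cA \bu - K \psi, \; \cA' \bu' - K' \psi' \big) = 0 \quad \mbox{for all } \bu' \in \cX.
\end{equation}
Here $\cA, \cA' : \cX \to L^2(B)$ and $K, K' : L^2(B) \to L^2(B)$ are bounded linear operators, and $L^2(B)$ consists of vector fields in the Maxwell case.

\begin{definition}
Let $\Lambda \ge 1$ and $\kappa > 0$. The quadruple $(\cA, \cA', K, K')$ is \emph{$(\Lambda, \kappa)$-admissible} if
\begin{enumerate}
\item[i)] $\cA T_m = \pi_m \cA$, $\cA' T_m = \pi_m \cA'$, and $K, K'$ commute with $\pi_m$, for all $m \ge 2$;
\item[ii)] $\| \cA \|, \| \cA' \| \le \Lambda$ and $\| K \|, \| K' \| \le \kappa^2$;
\item[iii)] $\Re (\cA \bu, \cA' \bu) \ge \Lambda^{-1} \| \bu \|_{\cX}^2$ for all $\bu \in \cX$.
\end{enumerate}
\end{definition}

Here is the main estimate of this section.

\begin{lemma}\label{lem-decay}
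Let $\bu \in \cX$ satisfy \eqref{VF} for a $(\Lambda, \kappa)$-admissible quadruple. There are $C_0 = C_0(\Lambda)$, $m_0 = m_0(\Lambda, \kappa)$, and $C = C(\Lambda, \kappa, d)$ such that $\| \bu \|_{\cX} \le 2 \| \bu - T_{m_0} \bu \|_{\cX}$ and
\begin{equation}\label{decay}
\| T_m \bu \|_{\cX} + \| \pi_m \psi \| \le C \frac{(C_0 \kappa)^m}{m!} \| \bu \|_{\cX} \quad \mbox{for } m \ge 2.
\end{equation}
\end{lemma}

\begin{proof}
Set $\bu_m = T_m \bu$, $\psi_m = T^2_m \psi$, and $b_m = \| \bu_m \|_{\cX}$. For $m \ge 4$, we have $\psi - \psi_{m-2} \in Q^2 \cP_{m-4} \subset \cP_m$. Hence, by \eqref{Jackson},
\begin{equation}\label{decay-1}
\| \pi_m \psi \| \le \| \psi_{m-2} \| \le \frac{b_{m-2}}{(m-2)(m-3)}.
\end{equation}
Let $m \ge 6$ and take $\bu' = \bu_m$ in \eqref{VF}. Since $\cA' \bu_m \perp \cP_m$ and $K' \psi_m \perp \cP_{m-2}$, we obtain
\[
(\cA \bu_m, \cA' \bu_m) = (K \pi_m \psi, \cA' \bu_m) + (\cA \bu_{m-2} - K \pi_{m-2} \psi, K' \psi_m).
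\]
It follows from \eqref{Jackson} and \eqref{decay-1} that, for some $C_\Lambda$ depending only on $\Lambda$,
\begin{equation}\label{recursion}
b_m \le C_\Lambda \Big( \frac{\kappa^2}{m^2} \, b_{m-2} + \frac{\kappa^4}{m^4} \, b_{m-4} \Big).
\end{equation}
Choose $C_0$ such that $C_\Lambda (C_0^{-2} + C_0^{-4}) \le 1$. Since $b_m \le \| \bu \|_{\cX}$ for all $m$, estimate \eqref{decay} follows by induction from \eqref{recursion} and from \eqref{decay-1}. For $m_0$ large, \eqref{recursion} also gives $b_{m_0} \le \| \bu \|_{\cX}/2$, which is the remaining assertion.
\end{proof}

For nearly spherical ellipsoids we need additional decay in the angular variable. We obtain it by conjugating with a weight, in the manner of Combes and Thomas \cite{CT}.

On functions, let $\Pi_\ell$ be the projection onto the spherical harmonics of degree $\ell$ in the angular variable. On vector fields in $\mR^3$, let $\Pi_\ell$ be the projection onto the isotypic component of the $(2\ell+1)$-dimensional representation of $SO(3)$, for the action $f \mapsto O f(O^{-1} \cdot)$. The Cartesian components of a field in its range involve only spherical harmonics of degrees $\ell - 1$, $\ell$, and $\ell + 1$.

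Each $\Pi_\ell$ is a weighted average of rotations. It thus commutes with $\nabla$, $\curl$, $\Delta$, and $T^s_m$, and it is an orthogonal projection both in $L^2(B)$ and in $\cX$. For $\rho \ge 1$ and $L \in \mathbb{N}$, set
\[
R = \sum_{\ell \ge 0} \rho^{\min\{\ell, L\}} \Pi_\ell.
\]
We say that a bounded operator $G$ has \emph{width} $b$ if $\Pi_{\ell'} G \Pi_\ell = 0$ for $|\ell - \ell'| > b$. Splitting $G$ into its $2b+1$ diagonals, we then have
\begin{equation}\label{band}
\| R^{\pm 1} G R^{\mp 1} \| \le (2b+1) \rho^b \| G \|.
\end{equation}

\begin{lemma}\label{lem-entire}
Let $\rho \ge 1$ and let $\bu \in \cX$ satisfy \eqref{VF}. Assume that
\begin{equation}\label{conj}
\big( R \cA R^{-1}, \; R^{-1} \cA' R, \; R K R^{-1}, \; R^{-1} K' R \big)
\end{equation}
is $(\Lambda, \kappa)$-admissible for every $L$. Let $f$ be a linear combination of $\cA \bu$, $K \psi$, $\psi$, and, in the Maxwell case, $\nabla \phi$. Then $f$ extends to an entire function of exponential type, and
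\begin{equation}\label{trace-decay}
\| \Pi_\ell f \|_{L^2(\mS)} \le C \frac{(C_1 \kappa/\rho)^\ell}{\ell!} \quad \mbox{for } \ell \ge 0,
\end{equation}
where $C_1$ depends only on $\Lambda$ and $d$, and $C$ is independent of $\ell$.
\end{lemma}

\begin{proof}
Since $R$ is self-adjoint, $R \bu$ satisfies \eqref{VF} for the quadruple \eqref{conj}. The kernel of $T_{m_0}$ is finite-dimensional and invariant under rotations. Hence $R \bu - T_{m_0} R \bu = R (\bu - T_{m_0} \bu)$ is bounded in $\cX$ uniformly in $L$.

Write $f = \sum_m f_m$ with $f_m \in \cP_m \cap \cP_{m-1}^\perp$. Applying Lemma~\ref{lem-decay} to $R \bu$, we get $\| R f_m \| \le C (2 C_0 \kappa)^m/m!$, with $C$ independent of $m$ and $L$. Therefore
\begin{equation}\label{fm}
\| f_m \| + \rho^\ell \| \Pi_\ell f_m \| \le C \frac{(2 C_0 \kappa)^m}{m!} \quad \mbox{for all } m, \ell.
\end{equation}
Expanding in products of Legendre polynomials on a cube contained in $B$, one has
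\[
|h(z)| \le C_d^{m+1} (1 + |z|)^m \| h \| \quad \mbox{for } h \in \cP_m \mbox{ and } z \in \mC^d.
\]
By \eqref{fm}, the series $\sum_m f_m$ converges on $\mC^d$ to a function of exponential type. Finally, $\Pi_\ell f_m$ belongs to $\cP_m$ and vanishes for $m < \ell - 1$. Summing over $m \ge \ell - 1$ gives \eqref{trace-decay}.
\end{proof}

We end this subsection with a criterion for being a Herglotz wave. It relies on the symmetry of the kernel $e^{i k A y \cdot \theta}$ in $(y, \theta)$, which also underlies Whittaker's integral equation for Mathieu functions \cite[Chapter XIX]{WW}.

\begin{lemma}\label{lem-Herglotz}
Let $k > 0$ and let $v \in H^2(D)$ satisfy $\Delta v + k^2 v = 0$. Set $f(y) = v(Ay)$ for $y \in \mS$. Assume that one of the following conditions holds:
\begin{enumerate}
\item[i)] $f(y) = \int e^{i k x \cdot y} \, d\mu(x)$ for a complex measure $\mu$ with compact support in $D$;
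\item[ii)] $\| \Pi_\ell f \|_{L^2(\mS)} \le C (k r/2)^\ell/\ell!$ for all $\ell$, for some $0 < r < a_d$.
\end{enumerate}
Then $v$ is a Herglotz wave with real-analytic density.
\end{lemma}

\begin{proof}
We first check that ii) implies i). By the Funk--Hecke formula, the operator on $L^2(\mS)$ with kernel $e^{i k r' \theta \cdot y}$ acts on spherical harmonics of degree $\ell$ as multiplication by $c \, i^\ell J_{\ell + d/2 - 1}(k r')$, with $c \neq 0$ independent of $\ell$. Choose $r' \in (r, a_d)$ such that none of these numbers vanishes. Their moduli are comparable to $(k r'/2)^\ell/\Gamma(\ell + d/2)$. Hence i) holds with a measure having an $L^2$ density on $r' \mS$.

Assume now i). By the mean value property of plane waves, we may convolve $\mu$ with a suitably normalized radial function and assume that $\mu \in C^\infty_c(D)$. Let $\cE$ be the finite-dimensional space of solutions of $\Delta \varphi + k^2 \varphi = 0$ in $H^1_0(D)$. Its elements are analytic up to the boundary \cite{MN}. For $\varphi \in \cE$, set
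\[
\mathcal{H} \varphi (x) = \int_{\partial D} e^{i k x \cdot A^{-1} x'} \partial_\nu \varphi(x') \, dS(x').
\]
The substitution $x' = A \theta$ shows that $\mathcal{H} \varphi$ is a Herglotz wave with analytic density. For $x \in \partial D$, the exponential is a plane wave in $x'$ of wave number $k$, so $\mathcal{H} \varphi(x) = 0$ by Green's formula. Thus $\mathcal{H}$ maps $\cE$ into $\cE$. If $\mathcal{H} \varphi = 0$, then $\partial_\nu \varphi = 0$, and so $\varphi = 0$. Hence $\mathcal{H} \cE = \cE$.

By i) and Green's formula,
\[
\int_D \mu \, \mathcal{H} \varphi = \int_{\partial D} v \, \partial_\nu \varphi = 0 \quad \mbox{for all } \varphi \in \cE.
\]
By the Fredholm alternative, there is $Z \in H^1_0(D)$ with $\Delta Z + k^2 Z = \mu$, and $\partial_\nu Z$ is analytic by \cite{MN}. For $y \in \mS$, we obtain
\[
v(Ay) = \int_D e^{i k x \cdot y} \mu(x) \, dx = \int_{\partial D} e^{i k x \cdot y} \partial_\nu Z(x) \, dS(x) = v_g(Ay),
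\]
where $g(\theta) = \det A \, |A^{-1} \theta| \, \partial_\nu Z(A \theta)$ is analytic. Therefore $v - v_g \in \cE = \mathcal{H} \cE$, and the conclusion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

Set $\tilde v(y) = v(Ay)$, $\tilde w(y) = w(Ay)$, $\psi = \tilde w - \tilde v \in H^2_0(B)$, and $P = - \sum_j a_j^{-2} \partial_j^2$. Then
\begin{equation}\label{w-psi}
k^2 (n-1) \tilde w = P \psi - k^2 \psi \quad \mbox{and} \quad P \tilde w = k^2 n \tilde w \quad \mbox{in } B.
\end{equation}
Hence \eqref{VF} holds with $\cA = \cA' = P$, $K = k^2$, and $K' = k^2 n$. Set $\kappa = k \max\{1, \sqrt n\}$. By Plancherel's theorem, $\| \Delta h \| \le \| P h \| \le a_d^{-2} \| \Delta h \|$ on $H^2_0(B)$. Together with \eqref{commute}, this shows that the quadruple is $(a_d^{-2}, \kappa)$-admissible. Assertion 1) follows from \eqref{w-psi} and Lemma~\ref{lem-entire} with $\rho = 1$.

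To prove assertion 2), let $\rho \ge 1$ satisfy $\rho \ec \le 1/10$. The operator $P + \Delta : \cX \to L^2(B)$ has norm at most $a_d^{-2} - 1 \le 2 \ec^2$. It has width $2$, because $\partial_j$ changes the degree of a spherical harmonic component by one. By \eqref{band},
\[
\| R^{\pm 1} P R^{\mp 1} + \Delta \| \le 10 \rho^2 \ec^2 \le 1/10.
\]
Thus \eqref{conj} is $(2, \kappa)$-admissible, and \eqref{trace-decay} holds for $f = \tilde v$ with a constant $C_1 \ge 1$ depending only on $d$.

Take $\rho = 4 C_1 \max\{1, \sqrt n\}$. This choice is allowed when $\max\{1, n\} \, \ec^2 \le c_d := (40 C_1)^{-2}$. Condition ii) of Lemma~\ref{lem-Herglotz} then holds with $r = 1/2 < a_d$, and assertion 2) follows. \qed

\subsection{Proof of Theorem~\ref{thm2}}

Replace $E$ and $\hE$ by $A E(Ay)$ and $A \hE(Ay)$, keeping the same notation. The equations become
\[
\cC E = k^2 \eps E \quad \mbox{and} \quad \cC \hE = k^2 \heps \hE \quad \mbox{in } B,
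\]
where
\[
\cC = \curl M \curl, \quad M = \frac{A^2}{\det A}, \quad \eps = (\det A) A^{-1} N A^{-1}, \quad \heps = (\det A) A^{-2}.
\]
The two systems play symmetric roles in the estimates below, so we may assume that $\chi := \eps - \heps$ is positive definite.

In the original variables, the extension of $\curl (E - \hE)$ by zero is divergence-free and has its curl in $L^2(\mR^3)$. It is thus in $H^1(\mR^3)$. Consequently, after the change of variables, $\curl (E - \hE) \in [H^1_0(B)]^3$.

We use the following form of Poincar\'e's lemma \cite{CMc}: every divergence-free $V \in [H^1_0(B)]^3$ equals $\curl \psi$ for some $\psi \in [H^2_0(B)]^3$ with $\| \Delta \psi \| \le C \| \nabla V \|$. After a projection, one can take $\psi \in Y$, and $\psi$ is then unique. Since the curl-free fields of $H_0(\curl, B)$ belong to $\nabla H^1_0(B)$, we can write
\[
E - \hE = k^2 \psi + \nabla \phi \quad \mbox{with } \bu = (\psi, \phi) \in \cX.
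\]
Moreover, $|\xi \times M V| \ge c |\xi| |V|$ for $\xi \in \mR^3$ and $V \in \mC^3$ with $\xi \cdot V = 0$. Poincar\'e's lemma and Plancherel's theorem therefore give
\begin{equation}\label{gauge}
\| \Delta \psi' \| \le C \| \nabla \curl \psi' \| \le C \| \cC \psi' \| \quad \mbox{for all } \psi' \in Y.
\end{equation}

Subtracting the two systems, we find
\[
\chi E = \cC \psi - \heps \nabla \phi - k^2 \heps \psi.
\]
On the other hand, the equation of $E$ and its consequence $\dive (\eps E) = 0$ yield
\[
\big( E, \; \cC \psi' - \eps \nabla \phi' - k^2 \eps \psi' \big) = 0 \quad \mbox{for all } (\psi', \phi') \in \cX.
\]
Hence $E = \cA \bu - K \psi$ and \eqref{VF} holds, with
\[
\cA \bu = \chi^{-1} (\cC \psi - \heps \nabla \phi), \quad \cA' \bu = \cC \psi - \eps \nabla \phi, \quad K = k^2 \chi^{-1} \heps, \quad K' = k^2 \eps.
\]
For every $\bu \in \cX$, we have $\cA' \bu = \chi (\cA \bu - \nabla \phi)$ and $(\cC \psi, \nabla \phi) = 0$. It follows that
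\begin{equation}\label{coercive}
(\cA \bu, \cA' \bu) = (\chi \cA \bu, \cA \bu) + (\heps \nabla \phi, \nabla \phi).
\end{equation}
The right-hand side corresponds to the quantity \eqref{NS-quantity} of \cite{NS}. It controls $\| \nabla \phi \|^2 + \| \cC \psi \|^2$, and hence $\| \bu \|_{\cX}^2$ by \eqref{gauge}. In view of \eqref{commute}, the quadruple is admissible for some $(\Lambda, \kappa)$. Lemma~\ref{lem-entire} with $\rho = 1$, applied to $E$ and to $\hE = E - k^2 \psi - \nabla \phi$, gives assertion 1).

We turn to assertion 2), and let $\delta = \ec^2 + |N - nI|$ be small. For $A = I$ and $N = nI$, the operators $\cA$, $\cA'$, $k^{-2} K$, and $k^{-2} K'$ commute with $R$. For general $A$ and $N$, they differ from these reference operators by at most $C_n \delta$ in norm. They have width $4$, since multiplication by a constant matrix has width $2$ by the Clebsch--Gordan rule.

By \eqref{band} and \eqref{coercive}, there are positive constants $\Lambda$, $\kappa_0$, and $c$, depending only on $n$, such that \eqref{conj} is $(\Lambda, \kappa_0 k)$-admissible whenever $\rho^4 \delta \le c$. Then \eqref{trace-decay} holds for both fields.

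Return to the original variables, and let $v$ be a Cartesian component of the field $\hE$ of \eqref{ITP-M}. Since $\dive \hE = 0$, we have $\Delta v + k^2 v = 0$. By \eqref{trace-decay}, the function $f(y) = v(Ay)$ satisfies
\[
\| \Pi_\ell f \|_{L^2(\mS)} \le C \frac{(C_2 k/\rho)^\ell}{\ell!},
\]
with $C_2 \ge 1$ depending only on $n$. Take $\rho = 4 C_2$, and then $\delta_n \le \min\{1/2, c \rho^{-4}\}$ small enough. By Lemma~\ref{lem-Herglotz} with $r = 1/2$, we have $\hE = v_g$ for an analytic vector density $g$. Finally, $\dive \hE = 0$ gives $\theta \cdot g(\theta) = 0$. \qed

\section{Fourier approach on the complexified boundary}\label{sect-Fourier}

This section contains the proof of Theorem~\ref{thm3}. After some preliminaries, we treat its two assertions in turn.

\subsection{Preliminaries}

The quadric
\[
\Gamma_{\mC} = \Big\{ x \in \mC^d; \; \sum_{j=1}^d x_j^2/a_j^2 = 1 \Big\}
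\]
is a connected complex manifold, and $\partial D$ is a totally real submanifold of maximal dimension. An entire function vanishing on $\partial D$ thus vanishes on $\Gamma_{\mC}$. By Theorem~\ref{thm1}, every solution of \eqref{ITP} satisfies
\begin{equation}\label{complex-Cauchy}
v = w \quad \mbox{and} \quad \nabla v = \nabla w \quad \mbox{on } \Gamma_{\mC}.
\end{equation}

We will use Volterra equations in the complex domain, as in \cite{Vekua}. Let $H \subset \mC$ be open and convex, and let $\tau_0 \in H$. If the vector $G$ is holomorphic on $H$ and the matrix $\mathcal{K}$ is holomorphic on $H \times H$, then, by Picard iteration along segments,
\begin{equation}\label{Volterra}
X(\tau) = G(\tau) + \int_{\tau_0}^\tau \mathcal{K}(\tau, s) X(s) \, ds
\end{equation}
has a unique holomorphic solution on $H$. The next lemma produces such equations from Laplace transforms. We write $\mC^* = \mC \setminus \{0\}$.

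\begin{lemma}\label{lem-Laplace}
Let $|\zeta_0| = 1$, let $\gamma_0$ be the ray $\{ t \zeta_0; \; t \ge 1 \}$, and set
\[
H_h = \{ \tau \in \mC; \; \Re (i \zeta_0 \tau) > h \}.
\]
Let $f$ be continuous on $\gamma_0$ with $|f(\zeta)| \le C e^{h |\zeta|/2}$, and set $X(\tau) = \int_{\gamma_0} f(\zeta) e^{-i \tau \zeta/2} \, d\zeta$ for $\tau \in H_h$. Let $\tau_0 \in H_h$ and let $G$ be holomorphic on $\mC^* \times \mC$. There are holomorphic functions $U$ and $V$ on $\mC^* \times \mC$ such that, for $\lambda \in \mC^*$ and $\tau \in H_h$,
\[
\int_{\gamma_0} G(\lambda, 1/\zeta) f(\zeta) e^{-i \tau \zeta/2} \, d\zeta = G(\lambda, 0) X(\tau) + \int_{\tau_0}^\tau U(\lambda, \tau - s) X(s) \, ds + V(\lambda, \tau).
\]
\end{lemma}

\begin{proof}
Set $X^{[l]}(\tau) = \int_{\gamma_0} \zeta^{-l} f(\zeta) e^{-i \tau \zeta/2} \, d\zeta$. Then $\partial_\tau X^{[l]} = -\frac{i}{2} X^{[l-1]}$. For $l \ge 1$, Taylor's formula gives
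\[
X^{[l]}(\tau) = \sum_{m=0}^{l-1} \frac{(-i/2)^m (\tau - \tau_0)^m}{m!} X^{[l-m]}(\tau_0) + \frac{(-i/2)^l}{(l-1)!} \int_{\tau_0}^\tau (\tau - s)^{l-1} X(s) \, ds.
\]
The numbers $X^{[l]}(\tau_0)$ are bounded, since $|\zeta| \ge 1$ on $\gamma_0$. It remains to multiply by the Taylor coefficients of $G(\lambda, \cdot)$ and to sum over $l$; all the series converge locally uniformly.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}, assertion 1)}

The disc is covered by Theorem~\ref{thm1}, so let $\ec > 0$. Set
\[
(v_1, k_1) = (v, k), \quad (v_2, k_2) = (w, k \sqrt n), \quad \kappa = \max\{k_1, k_2\}.
\]
The assumption $n \ec^2 \le 1$ reads $\kappa \ec \le k$.

We use the coordinates $z = x_1 + i x_2$ and $z_* = x_1 - i x_2$ on $\mC^2$, in which $\Delta = 4 \partial_z \partial_{z_*}$. By Theorem~\ref{thm1}, for some $M > 0$,
\begin{equation}\label{type}
|v_j| + |\nabla v_j| \le C e^{M (|z| + |z_*|)}.
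\end{equation}
Splitting into even and odd parts in $x_2$, we may assume that $v_j(z_*, z) = \sigma v_j(z, z_*)$ for $j = 1, 2$, with $\sigma \in \{-1, 1\}$.

Set $p = (1 + a_2)/2$ and $q = (1 - a_2)/2$, so that $p + q = 1$ and $4pq = \ec^2$. The curve $\Gamma_{\mC}$ is given by
\[
z = p \zeta + q/\zeta, \quad z_* = q \zeta + p/\zeta, \qquad \zeta \in \mC^*.
\]
By \eqref{complex-Cauchy}, the following two functions of $\zeta$ do not depend on $j$:
\[
f_0 = v_j \quad \mbox{and} \quad f_1 = (p - q \zeta^{-2}) \partial_z v_j - (q - p \zeta^{-2}) \partial_{z_*} v_j.
\]

\medskip
\noindent\emph{Step 1: A generating function for the density.} Set
\[
c_{j,m} = \Big( \frac{2}{i k_j} \Big)^m \partial_z^m v_j(0) \quad \mbox{and} \quad \Phi_j(\lambda) = c_{j,0} + 2 \sum_{m \ge 1} c_{j,m} \lambda^m.
\]
By \eqref{type}, the series converges for small $\lambda$. It suffices to prove that
\begin{equation}\label{goal}
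\Phi_1 \mbox{ extends to a bounded holomorphic function on } \{ |\lambda| < 1 \},
\end{equation}
and that it extends to a larger disc if $\kappa \ec < k$. Indeed, the function
\[
g(\cos t, \sin t) = \frac{1}{2\pi} \Big( c_{1,0} + \sum_{m \ge 1} c_{1,m} (e^{imt} + \sigma e^{-imt}) \Big)
\]
is then in $L^2(\mS)$, and is analytic if $\kappa \ec < k$. The derivatives $\partial_z^m$ and $\partial_{z_*}^m$ of $v - v_g$ vanish at the origin. By the Helmholtz equation, so do all the mixed derivatives, and $v = v_g$.

\medskip
\noindent\emph{Step 2: A functional equation.} We integrate a closed form depending on a spectral parameter, as in the method of Fokas \cite{Fokas}. For $\lambda \in \mC^*$, set
\[
\varphi = \frac{i k_j}{2} \Big( \frac{z}{\lambda} + \lambda z_* \Big), \qquad
\omega_{j, \lambda} = e^{-\varphi} \Big[ \Big( \partial_z v_j + \frac{i k_j}{2 \lambda} v_j \Big) dz - \Big( \partial_{z_*} v_j + \frac{i k_j \lambda}{2} v_j \Big) dz_* \Big].
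\]
Since $4 \partial_z \partial_{z_*} v_j + k_j^2 v_j = 0$, this form is closed on $\mC^2$.

Consider paths from the origin to infinity that stay within bounded distance of a ray of the open convex cone $\{ \Re \varphi > M (|z| + |z_*|) \}$. The integral of $\omega_{j, \lambda}$ is the same along all of them. Indeed, by \eqref{type} and convexity, the integral over a segment joining distant points of two such paths tends to zero.

For small $|\lambda|$, the cone contains a ray of $\{z_* = 0\}$, and termwise integration shows that the common value is $\Phi_j(\lambda)$. For large $|\lambda|$, it contains a ray of $\{z = 0\}$, and the common value is $-\sigma \Phi_j(1/\lambda)$.

On $\Gamma_{\mC}$, we have $\varphi = \frac{i}{2} (\tau \zeta + \tau_*/\zeta)$, where
\begin{equation}\label{tau}
\tau = k_j (p/\lambda + q \lambda) \quad \mbox{and} \quad \tau_* = k_j (q/\lambda + p \lambda),
\end{equation}
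and
\begin{equation}\label{omega-curve}
\omega_{j, \lambda} = e^{-\varphi} \Big[ f_1 + \frac{i k_j}{2} \Big( \frac{p}{\lambda} - q \lambda + \Big( p \lambda - \frac{q}{\lambda} \Big) \zeta^{-2} \Big) f_0 \Big] d\zeta.
\end{equation}

We now take $\tau \in \Sigma := \mC \setminus [-\kappa \ec, \kappa \ec]$ as the independent variable. Let $r_j(\tau) = \sqrt{\tau^2 - k_j^2 \ec^2}$ be the branch with $r_j(\tau) \sim \tau$ at infinity. The first equation in \eqref{tau} has the roots
\[
\lambda_j^\pm(\tau) = \frac{\tau \pm r_j(\tau)}{2 k_j q}, \quad \mbox{which satisfy} \quad k_j \Big( \frac{p}{\lambda_j^\pm} - q \lambda_j^\pm \Big) = \mp r_j.
\]
These roots are holomorphic on $\Sigma$, their product is $p/q$, and $\lambda_j^- \to 0$ as $\tau \to \infty$. The value of $\tau_*$ at $\lambda = \lambda_j^+(\tau)$ is
\[
S_j(\tau) = \alpha \tau + \beta r_j(\tau), \quad \mbox{where } \alpha = \frac{p^2 + q^2}{2pq} > 1 \mbox{ and } \beta = \frac{p^2 - q^2}{2pq} > 0.
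\]
By \eqref{tau}, $\lambda_j^-(S_j(\tau)) = 1/\lambda_j^+(\tau)$ for large $\tau$.

Fix $\zeta_0 \in \{1, -1, i, -i\}$, and let $\gamma_0$ and $H_h$ be as in Lemma~\ref{lem-Laplace}. Set $h_0 = 0$ if $\zeta_0 = \pm 1$, and $h_0 = \kappa \ec$ if $\zeta_0 = \pm i$. The four half-planes $H_{h_0}$ are $\{ \pm \Im \tau > 0 \}$ and $\{ \pm \Re \tau > \kappa \ec \}$, and their union is $\Sigma$. The function $r_j$ takes no real value on the first two, and no purely imaginary value on the last two. Hence $\Re (i \zeta_0 r_j) > 0$ on $H_{h_0}$, and
\begin{equation}\label{expand}
S_j(H_h) \subset H_{\alpha h} \quad \mbox{for } h \ge h_0.
\end{equation}

Let $h_1 > \max\{2M, h_0\}$ be large. For $\tau \in H_{h_1}$, let $\Psi_j^\pm(\tau)$ be the integral of $\omega_{j, \lambda_j^\pm(\tau)}$ along the segment from the origin to the point $\zeta = \zeta_0$ of $\Gamma_{\mC}$, followed by the curve $\zeta \in \gamma_0$. This path stays within bounded distance of the ray through $\zeta_0 (p, q)$, which lies in the above cone. Therefore, on $H_{h_1}$,
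\begin{equation}\label{functional}
\Psi_j^- = \Phi_j \circ \lambda_j^- \quad \mbox{and} \quad \Psi_j^+ = -\sigma \, \Psi_j^- \circ S_j.
\end{equation}

Let $X = (X_0, X_1)$, where $X_l(\tau) = \int_{\gamma_0} f_l(\zeta) e^{-i \tau \zeta/2} \, d\zeta$, and fix $\tau_0 \in H_{h_1}$. The integral over the initial segment is holomorphic in $\lambda \in \mC^*$. Thus \eqref{omega-curve} and Lemma~\ref{lem-Laplace} give
\begin{multline}\label{Psi-X}
\Psi_j^\pm(\tau) = X_1(\tau) \mp \frac{i}{2} r_j(\tau) X_0(\tau) \\
+ \int_{\tau_0}^\tau U_j \big( \lambda_j^\pm(\tau), \tau - s \big) \cdot X(s) \, ds + V_j \big( \lambda_j^\pm(\tau), \tau \big),
\end{multline}
where $U_j$ and $V_j$ are holomorphic on $\mC^* \times \mC$.

\medskip
\noindent\emph{Step 3: Analytic continuation.} Suppose that $X$ extends holomorphically to $H_h$ for some $h_0 < h \le h_1$. By \eqref{Psi-X}, so do the functions $\Psi_j^\pm$. Set $h' = \max\{h/\alpha, h_0\}$. By \eqref{expand}, $\Psi_j^- \circ S_j$ is holomorphic on $H_{h'}$.

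In the second identity of \eqref{functional}, regard the right-hand side as known and substitute \eqref{Psi-X} on the left, for $j = 1, 2$. We obtain a linear system for $X$. The matrix multiplying $X(\tau)$ has determinant $\frac{i}{2} (r_2 - r_1)$. This never vanishes, because
\begin{equation}\label{det}
r_1^2 - r_2^2 = (n-1) k^2 \ec^2 \neq 0.
\end{equation}
The system thus has the form \eqref{Volterra} on $H_{h'}$. Its solution coincides with $X$ on $H_{h_1}$, by uniqueness. Hence $X$ extends to $H_{h'}$, and by iteration $X$ and $\Psi_j^-$ extend to $H_{h_0}$.

This holds for each of the four choices of $\zeta_0$. The resulting functions $\Psi_j^-$ all equal $\Phi_j \circ \lambda_j^-$ near infinity. The non-empty intersections of the half-planes are convex and unbounded, so these functions define a single holomorphic function $\Psi_j^-$ on $\Sigma$.

The map $\lambda \mapsto k (p/\lambda + q \lambda)$ sends $\{ 0 < |\lambda| \le 1 \}$ onto $\mC \setminus k D$, where $\mR^2$ is identified with $\mC$. If $\kappa \ec < k$, this set is contained in $\Sigma$. The formula
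\begin{equation}\label{Phi-ext}
\Phi_1(\lambda) = \Psi_1^- \big( k (p/\lambda + q \lambda) \big)
\end{equation}
then extends $\Phi_1$ to a disc of radius greater than one, as required.

\medskip
\noindent\emph{Step 4: The case $\kappa \ec = k$.} Formula \eqref{Phi-ext} now extends $\Phi_1$ to a neighborhood of $\{ |\lambda| \le 1 \} \setminus \{ \pm 1 \}$. To obtain \eqref{goal}, we show that $\Psi_1^-$ is bounded near $\tau_\star = \pm \kappa \ec$.

Consider one of the half-planes $H_{h_0}$ whose boundary contains $\tau_\star$. As $\tau \to \tau_\star$,
\[
S_j(\tau) \to \pm \Big( \alpha \kappa + \beta \sqrt{\kappa^2 - k_j^2} \Big) \ec \in \Sigma,
\]
so $\Psi_j^- \circ S_j$ stays bounded. On bounded subsets of $\Sigma$, the functions $\lambda_j^\pm$ and $1/\lambda_j^\pm$ are bounded, and so is $(r_1 - r_2)^{-1}$ by \eqref{det}. The data of the Volterra system of Step 3 are therefore uniformly bounded along the segments $[\tau_0, \tau]$ with $\tau \in H_{h_0}$ close to $\tau_\star$. By Gr\"onwall's lemma, $X$ is bounded on these segments. By \eqref{Psi-X}, $\Psi_1^-$ is bounded near $\tau_\star$. This proves \eqref{goal}. \qed

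\subsection{Proof of Theorem~\ref{thm3}, assertion 2)}

Set $\kappa = k \sqrt n$, so that $\kappa > \kappa \ec > k$. We assume that $v = v_g$ and prove that $v = w = 0$. For $y \in \mS$,
\[
w(Ay) = v(Ay) = \int_{\mS} e^{i \kappa (k A \theta/\kappa) \cdot y} g(\theta) \, d\theta,
\]
and the points $k A \theta/\kappa$ lie in a compact subset of $D$. By Lemma~\ref{lem-Herglotz} with wave number $\kappa$, there is a real-analytic function $\tilde g$ on $\mS$ such that
\begin{equation}\label{w-Herglotz}
w(x) = \int_{\mS} e^{i \kappa x \cdot \theta} \tilde g(\theta) \, d\theta.
\end{equation}
It suffices to show that $\tilde g$ vanishes on a non-empty open set. Then $w = 0$, and $v = 0$ since its Cauchy data vanish.

We restrict $u = w - v$ to the points $(it, x')$ with $t \ge 0$ and $x' = (x_2, \dots, x_d) \in \mR^{d-1}$. There, $|v| \le C e^{kt}$ and $|u| + |\nabla u| \le C e^{\kappa t}$. Let $A' = \operatorname{diag}(a_2, \dots, a_d)$ and
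\[
\Omega_t = \big\{ x' \in \mR^{d-1}; \; |(A')^{-1} x'|^2 < 1 + t^2 \big\}.
\]
By \eqref{complex-Cauchy}, $u$ and $\nabla u$ vanish at $(it, x')$ for $x' \in \partial \Omega_t$. For $\eta \in \mC^{d-1}$, set
\[
J(t, \eta) = \int_{\Omega_t} u(it, x') e^{-i \eta \cdot x'} dx', \qquad G(t, \eta) = (\kappa^2 - k^2) \int_{\Omega_t} v(it, x') e^{-i \eta \cdot x'} dx'.
\]
We have $\Delta u + \kappa^2 u = -(\kappa^2 - k^2) v$. Since no boundary terms appear, it follows that
\begin{equation}\label{ODE}
\partial_t^2 J - \gamma^2 J = G, \quad \mbox{where } \gamma = \gamma(\eta) = \sqrt{\kappa^2 - \eta \cdot \eta} \mbox{ and } \Re \gamma \ge 0.
\end{equation}
With $h(\eta) = |A' \Im \eta|$, we also have
\begin{equation}\label{growth}
|G| \le C (1+t)^d e^{(k + h(\eta)) t} \quad \mbox{and} \quad |J| + |\partial_t J| \le C (1+t)^d e^{(\kappa + h(\eta)) t},
\end{equation}
uniformly for $\Im \eta$ in bounded sets. On the open set $\mathcal{O} = \{ \eta; \; \Re \gamma > k + h(\eta) \}$, the function
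\[
\Theta(\eta) := \lim_{t \to \infty} e^{-\gamma t} (\partial_t J + \gamma J)(t, \eta) = (\partial_t J + \gamma J)(0, \eta) + \int_0^\infty e^{-\gamma t} G(t, \eta) \, dt
\]
is therefore holomorphic. By \eqref{growth}, it vanishes wherever $\Re \gamma > \kappa + h(\eta)$.

Consider the ray $\eta = (0, \dots, 0, is)$ with $s \ge 0$. On it, $h(\eta) = s \sqrt{1 - \ec^2}$, and the Cauchy--Schwarz inequality gives
\[
\gamma = \sqrt{\kappa^2 + s^2} \ge \kappa \ec + s \sqrt{1 - \ec^2} > k + h(\eta).
\]
Thus the whole ray lies in $\mathcal{O}$. Since $\ec > 0$, we have $\Re \gamma > \kappa + h(\eta)$ in a neighborhood of its points with large $s$. By analytic continuation along the ray, $\Theta = 0$ near $\eta = 0$.

Choose $\delta > 0$ such that $\sqrt{\kappa^2 - \delta^2} > k$ and $\Theta(\eta) = 0$ for real $\eta$ with $|\eta| \le \delta$. For such $\eta$,
\[
(\partial_t J + \gamma J)(t, \eta) = - \int_t^\infty e^{\gamma (t-s)} G(s, \eta) \, ds,
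\]
and hence $|J| \le C (1+t)^d e^{kt}$. For real $\eta$ with $|\eta| > \delta$, we have $\gamma^2 \le \kappa^2 - \delta^2$, and we apply Duhamel's formula to \eqref{ODE}. In both cases, for a fixed $k'$ with $\sqrt{\kappa^2 - \delta^2} < k' < \kappa$, we obtain
\[
|J(t, \eta)| \le C e^{k' t} \quad \mbox{for } t \ge 0, \mbox{ uniformly in } \eta \in \mR^{d-1}.
\]

Let $\varphi \in C^\infty_c(\mR^{d-1})$. Its support is contained in $\Omega_t$ for large $t$. By Parseval's formula and the bound on $v$, we have $\int w(it, x') \varphi(x') \, dx' = O(e^{k' t})$. In view of \eqref{w-Herglotz}, this says that the entire function
\[
W(t) = \int_{\mS} e^{-\kappa t \theta_1} \hat \varphi(-\kappa \theta') \tilde g(\theta) \, d\theta
\]
is $O(e^{k' t})$ on the positive real axis. It is of exponential type and bounded on the imaginary axis. By the Phragm\'en--Lindel\"of principle, $|W(t)| \le C e^{k' \Re t}$ for $\Re t \ge 0$.

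By the Paley--Wiener theorem, the image of the measure $\hat \varphi(-\kappa \theta') \tilde g(\theta) \, d\theta$ under $\theta \mapsto -\kappa \theta_1$ vanishes on $(k', \infty)$. In particular,
\[
\int_{\{ \theta \in \mS; \; -\kappa \theta_1 > k' \}} \hat \varphi(-\kappa \theta') \tilde g(\theta) \, d\theta = 0 \quad \mbox{for all } \varphi \in C^\infty_c(\mR^{d-1}).
\]
This cap is non-empty and is a graph over $\theta'$. By the injectivity of the Fourier transform, $\tilde g$ vanishes on it. The proof is complete. \qed

\end{document}
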